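\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cK}{\mathcal K}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\defn}{\medskip\noindent{\bf Definition}\quad}

\begin{document}

\title{Closed braids are hard to compare:\\ transverse and Legendrian knot equivalence is PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that it is PSPACE-hard to decide whether two transverse knots, or two Legendrian knots, in the standard contact 3--sphere are isotopic. This holds even when they have the same knot type and the same classical invariants. It is also PSPACE-hard to decide whether two closed $n$--braids are joined by Markov moves which never use more than $n+1$ strands. Finally, the braid index of a knot is NP-hard to compute, and even to approximate within some constant factor greater than 1. All of these results come from one family of closed braids. We explain how to make the destabilizations of a closed braid imitate the independent sets of a graph, how to read an independent set from an arbitrary transverse representative, and how to follow that set through an isotopy.
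\end{abstract}

\section{Introduction}

This paper asks what it costs to attack the knot problem with closed braids. Birman and Hirsch \cite{BH} recognize the unknot by fixing the braid index and searching through conjugacy classes, and they set up their machinery with knotted knots in mind. For those, the program of Birman and Menasco \cite{BM1,BM2} has two parts: lower the braid index as far as possible, and then connect the representatives which remain while stabilizing as little as possible. If only positive Markov moves are allowed, the comparison problem becomes the classification of transverse knots.

We show that all of these tasks are intractable in general.
\begin{itemize}
\item[(A)] Deciding whether two transverse knots are transversely isotopic is PSPACE-hard. So is deciding whether two Legendrian knots are Legendrian isotopic.
\item[(B)] Deciding whether two closed $n$--braid representatives of a knot are joined by Markov moves through braids with at most $n+1$ strands is PSPACE-hard.
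\item[(C)] Computing the braid index of a knot is NP-hard. So is computing its maximal self-linking number.
\end{itemize}
It follows from (A) that, unless NP $=$ PSPACE, no polynomial bounds the number of Legendrian Reidemeister moves needed to pass between two fronts of the same Legendrian knot.

The proof has four steps.
\begin{enumerate}
\item From a graph we build a closed braid with one negative crossing for each vertex. The crossings which belong to any independent set can be removed together by destabilization.
\item We tie the braid into satellites, so that \emph{every} transverse representative can be cut open into a link with one component for each vertex, and one more.
\item The self-linking numbers of these components determine an independent set.
\item During a transverse isotopy this set changes by one vertex at a time, and its size stays above a fixed threshold.
\end{enumerate}

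Here is how these results relate to earlier work.
\begin{itemize}
\item In the smooth category, the known complexity results point the other way. Unknot recognition is in NP \cite{HLP} and in co-NP \cite{La1}. Lackenby \cite{La2} has bounded the number of Reidemeister moves by a polynomial for each link type, and asks whether one polynomial serves for all. Result (A) is a conditional negative answer to the Legendrian version of that question.

\item Dynnikov and Prasolov \cite{DP2} proved that Legendrian and transverse equivalence are decidable. Fronts of the unknot which resist simplification are studied in \cite{BCW}. We know of no earlier complexity lower bound for either equivalence problem, or for the braid index. The closest hardness results known to us concern other invariants of links with many components, or the length of Reidemeister sequences \cite{KT,MRST,MSS}.

\item Several ideas are borrowed. Birman and Menasco \cite[II]{BM2} showed that a negative flype need not be a transverse isotopy by passing to a link and comparing the self-linking numbers of its components; our invariant is of that kind. Murasugi and Przytycki \cite{MP} related reductions of the braid index to independent sets of edges in a Seifert graph. Our cutting construction rests on the uniform thickness theorem of Etnyre and Honda \cite{EH}, used in the spirit of Etnyre and V\'ertesi's work on satellites \cite{EV}.
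\end{itemize}

Section \ref{s:review} collects the results which we quote. Section \ref{s:braids} constructs the braids. In Section \ref{s:gates} we cut transverse representatives open and prove (C). Section \ref{s:unique} shows that the places where we cut are canonical, and Section \ref{s:reduction} proves (A) and (B). Appendix \ref{a:fronts} converts braids to Legendrian fronts, and Appendix \ref{a:graphs} contains a lemma about graphs.

\section{Closed braids, transverse knots and independent sets}
\label{s:review}

Knots and links are oriented. A bar denotes the mirror image, and $b(L)$ is the braid index of $L$. \emph{Markov moves} are conjugations, stabilizations and destabilizations.

For $i<j$ the \emph{band generator}
$$a(i,j)=a(j,i)=(\sigma_{j-1}\cdots\sigma_{i+1})\,\sigma_i\,(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}$$
is a half twist along an arc which passes in front of the intermediate strands. We say that it \emph{uses} the strands $i$ and $j$. The following facts are in \cite{BKL}.
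\begin{itemize}
\item[(B1)] Two band generators commute if they use four different strands and neither pair separates the other.
\item[(B2)] If $x\ne i,i+1$ then $\sigma_i^{-1}a(x,i+1)=a(x,i)\sigma_i^{-1}$.
\item[(B3)] Conjugation by $\sigma_{n-1}\cdots\sigma_1$ shifts all indices cyclically by one.
\end{itemize}
Suppose that strand $i+1$ is used by just one letter of a word, and that this letter is $\sigma_i^{-1}$. By (B3), deleting the letter and the strand is a negative destabilization, up to conjugacy. We also note that any $r$ strands determine an embedding of $B_r$ in $B_n$, which sends the Artin generators to the band generators joining consecutive chosen strands.

Let $\xi$ be the standard tight contact structure on $S^3$. We refer to \cite{Et} for transverse and Legendrian knots, and to \cite{Ho} for convex surfaces. Closed braids are transverse links, and every transverse link is transversely isotopic to a closed braid \cite{Be}. Two closed braids are transversely isotopic if and only if they are related by conjugations and positive stabilizations and destabilizations \cite{OS,Wr}. A negative stabilization induces the \emph{transverse stabilization} $S$, which is a well-defined operation on transverse isotopy classes of knots.

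A closed $n$--braid $\gamma$ with exponent sum $e$ has self-linking number $\slk(\gamma)=e-n$. Hence
\begin{equation}\label{e:n}
\slk(\gamma)+\slk(\bar\gamma)=-2n.
\end{equation}
For a transverse link with components $U_i$ we have
\begin{equation}\label{e:sum}
\slk\Big(\bigcup U_i\Big)=\sum_i\slk(U_i)+2\sum_{i<j}\operatorname{lk}(U_i,U_j).
\end{equation}
Write $\SL(L)$ for the largest self-linking number of a transverse representative of $L$.

\begin{theorem}[\cite{DP1,LM}]\label{t:jones}
A closed braid representative of a link $L$ with $b(L)$ strands has self-linking number $\SL(L)$.
\end{theorem}

\begin{theorem}[\cite{BM1}]\label{t:add}
For links $L_1,L_2$ we have $b(L_1\#L_2)=b(L_1)+b(L_2)-1$.
\end{theorem}

\begin{theorem}[\cite{EH}]\label{t:thick}
Negative torus knots are uniformly thick. In particular, a solid torus in $(S^3,\xi)$ whose core is a negative torus knot can be enlarged, by adding a collar, to a standard neighborhood of a Legendrian knot.
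\end{theorem}

We will use only one feature of a standard neighborhood: its boundary carries a meridian which can be made Legendrian with $\tb=-1$.

A set of vertices of a graph $G$ is \emph{independent} if no two of them are adjacent. The largest size of such a set is $\alpha(G)$.

\defn For independent sets $I,I'$, write $I\sim_kI'$ if they are joined by a sequence of independent sets of size at least $k-1$, each obtained from the preceding one by adding or removing a vertex.

\begin{theorem}[\cite{IDH}]\label{t:isr}
Given a graph and two independent sets $I,I'$ of size $k$, it is PSPACE-complete to decide whether $I\sim_kI'$.
\end{theorem}

\section{From graphs to closed braids}
\label{s:braids}

\subsection{A special case: one edge}

Take four strands $u^-<u^+<v^-<v^+$ and consider
$$\sigma_1^{-1}\sigma_3^{-1}\,a(u^+,v^-)^4\,a(v^+,u^-)^4 .$$
By (B2) we may slide $\sigma_1^{-1}$ past the first fourth power. After that it is the only letter which uses $u^+$, so we may destabilize. The result is the 3--braid
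$$\zeta=\sigma_2^{-1}\sigma_1^4\,a(1,3)^4 .$$
The two fourth powers commute, so we could instead have exchanged them and removed $\sigma_3^{-1}$. The next lemma shows that we cannot remove both crossings.

\begin{lemma}\label{l:edge}
The closure of $\zeta$ has braid index 3.
\end{lemma}

\begin{proof}
The closure has two components, with linking number 4. The only such closed 2--braid is the $(2,8)$ torus link, whose determinant is 8. On the other hand, $\zeta$ is conjugate to $\sigma_1^4\sigma_2\sigma_1^4\sigma_2^{-2}$. The reduced Burau representation at $-1$ is given by
$$\sigma_1\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\sigma_2\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.$$
The image of $\sigma_1^p\sigma_2\sigma_1^p\sigma_2^{-2}$ has trace $2+2p-2p^2$, so its closure has determinant $|2p^2-2p|$. For $p=4$ this is 24.
\end{proof}

\subsection{The general case}

Let $H$ be a graph with edges $e_1,\dots,e_m$. Replace each edge $e_j=hh'$ by a path $h,\,x_{h,j},\,x_{h',j},\,h'$. Call the resulting graph $G$, and let $N$ be its number of vertices. Order the vertices of $G$ in consecutive blocks, one for each vertex $h$ of $H$. The block of $h$ consists of the $x_{h,j}$ in order of \emph{decreasing} $j$, followed by $h$.

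Our braid has $6N+1$ strands. The lowest $4N$ are \emph{auxiliary}, with four consecutive ones for each vertex of $G$. Next comes a strand labelled $0$, the \emph{hub}. Above it are adjacent strands $v^-<v^+$ for each vertex $v$ of $G$, in the order just chosen.

Put $\nu_v=a(v^-,v^+)^{-1}$. For adjacent vertices $u,v$ put
$$[u,v]=a(u^+,v^-)^4,\qquad E(u,v)=[u,v]\,[v,u].$$
The two factors of $E(u,v)$ commute. Writing $x=x_{h,j}$ and $x'=x_{h',j}$ for the edge $e_j=hh'$, define
$$W=\prod_{j=1}^m E(x,x')\,E(h,x)\,E(h',x').$$

Choose distinct odd integers $q_v>2N+24m$, of size polynomial in $N$. Let $J_v$ be the closure of $\sigma_1^{q_v}\sigma_2^{-q_v}$. It is the connected sum of the $(2,q_v)$ torus knot and its mirror image, so $b(J_v)=3$. Replace each strand of this 3--braid by two parallel strands. Place the resulting 6--braid on the four auxiliary strands of $v$, the hub and $v^+$, and call it $\omega_v$.

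\defn The knot $K$ is the closure of
$$\beta=\prod_v\nu_v\;\cdot\;\prod_v\big(a(0,v^+)\,\omega_v\big)\;\cdot\;W .$$
The link $L$ is the closure of the word obtained by deleting the $N$ displayed letters $a(0,v^+)$. It has a component $U_v$ containing $v^\pm$ for each $v$, and a component $U_0$ containing the hub. We define $K_0$ and $L_0$ in the same way, but omitting all the $\omega_v$ and the auxiliary strands.

\medskip
The auxiliary strands of $v$ pass behind every band outside $\omega_v$, so they can be pulled across the axis to lie near $\omega_v$. Thus $\omega_v$ ties the hub and $v^+$, side by side, into the knot $J_v$. The framing is zero because $\sigma_1^{q_v}\sigma_2^{-q_v}$ has exponent sum zero.

Here is an equivalent description. Let $\Delta_v$ be a disc in the page just after the letter $a(0,v^+)$, namely a thin neighborhood of the arc which defines that letter. It meets $K_0$ twice, in the same direction. Put $O_v=\partial\Delta_v$. Then $K$ is obtained from $K_0$ by replacing a neighborhood of each $O_v$ by the exterior $X_v$ of $J_v$, so that $\Delta_v$ meets $\partial X_v$ in a meridian of $J_v$. Let $R_v$ be a regular neighborhood of $X_v\cup\Delta_v$. The $R_v$ are disjoint balls, each meeting $K$ in two arcs. We obtain $L$ from $K$ by inserting a negative half twist at each $\Delta_v$.

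\defn A vertex $v$ is \emph{sorted} in a word if, apart from $\nu_v$, every letter which uses $v^+$ precedes every letter which uses $v^-$.

\begin{lemma}\label{l:sort}
Let $I$ be an independent set of $G$. The letters of $W$ can be rearranged, using only {\rm(B1)}, so that every vertex of $I$ is sorted in $\beta$.
\end{lemma}

\begin{proof}
The word $a(0,v^+)\omega_v$ precedes $W$ and does not use $v^-$, so only $W$ matters.

Suppose that $h\in I$ is a vertex of $H$. The letters which use $h^-$ are the $[x_{h,j},h]$. Move them to the end of $W$, keeping their order. This is allowed. The only strands strictly between $x_{h,j}^+$ and $h^-$ belong to vertices $x_{h,i}$ with $i<j$, and these are not used after the $i$th factor of $W$. So $[x_{h,j},h]$ commutes with each letter which it has to pass. Do this for all such $h$.

Now suppose that $x=x_{h,j}\in I$. Then $h\notin I$ and $x'\notin I$, so the four letters which use $x^\pm$ have not been moved. Letters lying in different blocks commute, so we can arrange that the $j$th factor begins with
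$$[x,x']\,[x',x]\,[x,h]\,[h,x].$$
The strands $x'^+$ and $x^-$ lie outside the interval from $x^+$ to $h^-$. Hence the two middle letters commute, and exchanging them sorts $x$. At most one of $x,x'$ lies in $I$, so these rearrangements do not interfere with each other. They also leave the vertices of the preceding paragraph sorted.
\end{proof}

\defn Let $I$ be independent. In a word given by Lemma \ref{l:sort}, delete $\nu_v$ and identify $v^-$ with $v^+$, for each $v\in I$. The result is a braid $\beta_I$ with $6N+1-|I|$ strands.

\begin{lemma}\label{l:destab}
The braid $\beta_I$ does not depend on the rearrangement. If $v\in I$ then $\beta_{I-v}$ is obtained from $\beta_I$ by conjugations and one negative stabilization. In particular every $\beta_I$ represents $K$.
\end{lemma}

\begin{proof}
Two arrangements of the same letters are related by (B1) exactly when each pair of letters to which (B1) does not apply occurs in the same order in both. Identifying $v^-$ with $v^+$ creates new pairs of this kind only from one letter using $v^+$ and one using $v^-$. If $v$ is sorted in both arrangements, these pairs occur in the same order. This proves the first assertion.

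We may therefore compute $\beta_{I-v}$ from a word in which all of $I$ is sorted. By (B1) and (B2), slide $\nu_v$ to the right until it has passed every letter which uses $v^+$. These letters now use $v^-$ instead. Then $\nu_v$ is the only letter using $v^+$, and destabilizing gives $\beta_I$.
\end{proof}

These isotopies carry the discs $\Delta_v$ and the exteriors $X_v$ to those which are visible in $\beta_I$. Let $\gamma_I$ be the representative of $L$ obtained from $\beta_I$ by deleting the displayed letters $a(0,v^+)$.

\begin{lemma}\label{l:sub}
The sub-braids of $\gamma_I$ have the following properties.
\begin{enumerate}
\item $U_0$ has minimal index.
\item $U_v$ is a minimal index representative of $J_v$ if $v\in I$. Otherwise it is a negative stabilization of one.
\item If $u\in I$ and $v$ is adjacent to $u$, then $U_u\cup U_v$ has minimal index.
\end{enumerate}
\end{lemma}

\begin{proof}
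The component $U_0$ is the connected sum of all the $J_v$ and has $2N+1$ strands, so (1) follows from Theorem \ref{t:add}. The component $U_v$ is $\sigma_1^{q_v}\sigma_2^{-q_v}$, with the extra strand and crossing $\nu_v$ when $v\notin I$. This gives (2).

In (3) the sub-braid has 7 strands. It represents the closure of $\zeta$ with $J_u$ and $J_v$ tied into its components; if $u>v$, use (B3) to see this. By Lemma \ref{l:edge} and Theorem \ref{t:add}, its braid index is $3+2+2$.
\end{proof}

\section{Cutting open a transverse representative}
\label{s:gates}

An arbitrary transverse representative of $K$ need not resemble any $\beta_I$. Nevertheless we can always find places where half twists may be inserted as freely as in a braid.

\subsection{Gates}

\defn Let $\cK$ be a transverse knot of type $K$. A \emph{marking} is a diffeomorphism $\phi\colon(S^3,K)\to(S^3,\cK)$ which preserves both orientations. A \emph{gate} at $v$ for $\phi$ is an embedded cylinder $D\times[0,T]$ in the interior of $\phi(R_v)$ such that:
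\begin{enumerate}
\item on the cylinder $\xi=\ker(dt+\eta)$, where $\eta$ is a 1--form on the disc $D$;
\item $\cK$ meets the cylinder in two vertical segments, oriented upwards;
\item $D\times\{0\}$ is isotopic to $\phi(\Delta_v)$ through discs in the interior of $\phi(R_v)$ which meet $\cK$ transversally twice;
\item the two segments can be replaced by a transverse 2--braid $\sigma_1$, and also by a transverse 2--braid $\sigma_1^{-1}$, with the same endpoints.
\end{enumerate}
To \emph{open} the gate is to make the replacement by $\sigma_1^{-1}$.

\medskip
Inserting $\sigma_1^{\pm1}$ changes the self-linking number by $\pm1$. To see this, compute $\slk$ with a nowhere zero section of $\xi$ which is independent of $t$ on the cylinder.

The closed braid $\beta_I$ has a \emph{visible gate} at each $\Delta_v$, and opening all of these gives $\gamma_I$.

\begin{lemma}\label{l:gate}
For every $\cK$, every marking $\phi$ and every $v$, there is a gate at $v$ for $\phi$. The same holds for transverse representatives of $\bar K$.
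\end{lemma}

\begin{proof}
Both $J_v$ and $\bar J_v$ have a negative torus knot as a summand, so one argument covers both cases. Let $Y\subset\phi(X_v)$ be the exterior of that summand. Its complement is a solid torus which contains $\cK$. By Theorem \ref{t:thick} we can enlarge this solid torus, by a collar lying in $Y$, to a standard neighborhood of a Legendrian knot.

Extend $\phi(\Delta_v)$ by an annulus in $\phi(X_v)$ to a meridian disc $\Delta$ of this neighborhood, whose boundary is Legendrian with $\tb=-1$. The disc $\Delta$ lies in the interior of $\phi(R_v)$ and meets $\cK$ twice. Orient it so that both intersections are positive.

Tilt $\Delta$ near these two points so that they become nondegenerate positive singularities of its characteristic foliation. Then perturb $\Delta$ to be convex, with a transverse contact vector field $\partial_t$. The two singularities persist, at nearby points $p$ and $q$. After a small transverse isotopy, $\cK$ coincides near $\Delta$ with the flow lines of $\partial_t$ through $p$ and $q$. That isotopy extends to a contact isotopy supported in $\phi(R_v)$, so it is enough to find a gate for the adjusted knot.

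Since $\xi$ is tight and $\tb(\partial\Delta)=-1$, the dividing set of $\Delta$ is a single arc. So the positive region is a disc, and it contains both $p$ and $q$. Choose a closed disc $D$ inside that region with $p,q$ in its interior.

Multiply the contact Hamiltonian of $\partial_t$ by a cut-off function of $t$. This rescales the field and adds a component along the characteristic foliation. That component is tangent to $\partial\Delta$ and vanishes at $p$ and $q$. The new flow therefore embeds an invariant neighborhood $\Delta\times\mathbb R$, as close to $\Delta$ as we please, which meets $\cK$ exactly in $\{p,q\}\times\mathbb R$. Over $D$ the invariant contact form can be normalized to $dt+\eta$. Any braid in $D\times\mathbb R$ is transverse if it is performed slowly enough. Hence $D\times[0,T]$ is a gate for large $T$.
\end{proof}

\subsection{Reading off an independent set}

Opening a gate at $v$ splits off a transverse knot $U_v$ of type $J_v$. Define the \emph{defect} of the gate by
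$$d_v=\tfrac12\big(\SL(J_v)-\slk(U_v)\big).$$
It is a non-negative integer. The knot $U_v$ misses $\phi(R_u)$ for $u\ne v$. So $d_v$ depends only on the gate at $v$, and is unaffected by opening the others.

By Lemma \ref{l:destab}, the number $s=\slk(\beta_I)+2(N-|I|)$ does not depend on $I$. For a transverse representative $\cK$ of $K$ put
$$d(\cK)=\tfrac12\big(s-\slk(\cK)\big).$$
Thus $d(\beta_I)=N-|I|$ and $d(S\cK)=d(\cK)+1$.

\defn A \emph{system of gates} $g$ for $\phi$ consists of one gate at each vertex. We put $I(g)=\{v: d_v=0\}$.

\begin{prop}\label{p:read}
For any system of gates $g$ on $\cK$, the set $I(g)$ is independent and $|I(g)|\ge N-d(\cK)$. For the visible gates of $\beta_I$ we have $I(g)=I$.
\end{prop}

\begin{proof}
By Lemma \ref{l:sub} and Theorem \ref{t:jones}, the visible gates of $\beta_I$ have $d_v=0$ for $v\in I$ and $d_v=1$ otherwise. This is the last assertion.

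Opening all the gates of $g$ gives a transverse link of type $L$ with self-linking number $\slk(\cK)-N$. Define $d_0\ge0$ for its component $U_0$ by the same formula as $d_v$, using the knot type of $U_0$. The linking numbers depend only on $L$. So by (\ref{e:sum}) the quantity
$$d_0+\sum_v d_v-d(\cK)$$
does not depend on $\cK$ or $g$. For the visible gates of $\beta_I$ it is zero. Hence $\sum_vd_v\le d(\cK)$, which gives the bound on $|I(g)|$.

Let $u$ and $v$ be adjacent. By Lemma \ref{l:sub}(3) and Theorem \ref{t:jones}, the sub-braid $U_u\cup U_v$ of $\gamma_{\{u\}}$ has the largest self-linking number possible for its link type. It has $d_u+d_v=1$. By (\ref{e:sum}), every transverse representative of this two-component link has $d_u+d_v\ge1$. So $u$ and $v$ do not both lie in $I(g)$.
\end{proof}

\subsection{The braid index}

\begin{theorem}\label{t:index}
Every closed braid $\gamma$ which represents $K$ has at least $5N+1+d(\gamma)$ strands. Moreover
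$$b(K)=6N+1-\alpha(G),\qquad \SL(K)=s-2\big(N-\alpha(G)\big).$$
\end{theorem}

\begin{proof}
The mirror image of a negative stabilization is a positive one. So $\bar s=\slk(\bar\beta_I)$ does not depend on $I$. For the same reason, Lemma \ref{l:sub} and Theorem \ref{t:jones} show that every component of $\bar\gamma_I$ has maximal self-linking number.

Take any transverse representative of $\bar K$. Lemma \ref{l:gate} provides a system of gates, and inserting $\sigma_1$ in each gives a transverse link of type $\bar L$. By (\ref{e:sum}), the self-linking number of this link is at most $\slk(\bar\gamma_I)=\bar s+N$. Hence $\SL(\bar K)=\bar s$.

Applying (\ref{e:n}) to $\beta_I$ gives $s+\bar s=-2(5N+1)$. Applying it to $\gamma$ now gives the first assertion. Proposition \ref{p:read} shows that $d(\cK)\ge N-\alpha(G)$ for every $\cK$. Both bounds are attained by $\beta_I$ when $I$ is a maximum independent set.
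\end{proof}

\begin{cor}\label{c:index}
For knots given as closed braids, the following hold.
\begin{enumerate}
\item Computing the braid index, or the maximal self-linking number, is NP-hard.
\item There is an $\epsilon>0$ such that approximating the braid index within a factor $1+\epsilon$ is NP-hard.
\item Deciding whether a given closed braid has minimal index is co-NP-hard.
\end{enumerate}
\end{cor}

\begin{proof}
The word $\beta$ can be written down in polynomial time, and $\alpha(G)=\alpha(H)+m$ by Lemma \ref{l:graph}. This proves (1).

Suppose that $H$ is cubic with $r$ vertices. Let $\tau=r-\alpha(H)$ be the size of a smallest vertex cover, so that $\tau\ge r/2$. Then $N=4r$ and $b(K)=\frac{43}{2}r+1+\tau$. It is NP-hard to approximate $\tau$ for cubic graphs within some factor greater than 1 \cite{AK}, and (2) follows.

For (3), start with a graph $H_0$ and an integer $k$. Form $H$ by adding $k-1$ pairwise non-adjacent vertices, each joined to all of $H_0$. They form an independent set, which is maximum exactly when $\alpha(H_0)<k$. Let $I$ be a lift of this set to $G$, as in Appendix \ref{a:graphs}. Then $\beta_I$ has minimal index exactly when $\alpha(H_0)<k$.
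\end{proof}

\section{The cutting discs are canonical}
\label{s:unique}

To compare gates at the two ends of an isotopy, we need to know that the choice of marking does not matter. This section is purely topological. We assume from now on that $G$ is 2--connected.

Let $M$ be the exterior of $K_0\cup\bigcup O_v$. It is also the exterior of $K$ with the $X_v$ removed. Let $P$ be the union of the pairs of pants $P_v=\Delta_v\cap M$. The boundary of $P_v$ consists of two meridians of $K_0$ and a longitude $\ell_v$ of $O_v$. These curves are homologically non-trivial in $M$, so $P$ is incompressible. Since each $O_v$ links $K_0$, the manifold $M$ is irreducible.

We will use the link $L_0\cup\bigcup O_v$, and we keep the names $U_0,U_v$ for the components of $L_0$. All of its components are unknotted. The component $U_u$ links $U_v$ whenever $u$ and $v$ are adjacent. The circle $O_v$ links each of $U_v$ and $U_0$ once, and links nothing else. A surface which misses the discs $\Delta_v$ is unaffected when we pass from $K_0$ to $L_0$.

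\begin{lemma}\label{l:annulus}
Let $A\subset M$ be a properly embedded annulus, each of whose boundary curves is a meridian of $K_0$ or is parallel to some $\ell_v$. Then $A$ is boundary parallel.
\end{lemma}

\begin{proof}
First suppose that $A$ misses $P$. Its two boundary curves then have the same linking numbers, up to sign, with the components of $L_0$. This leaves two cases.

\emph{Both curves are meridians of one component $Z$ of $L_0$.} Cap $A$ off to a sphere which meets $Z$ twice. The other components of $L_0\cup\bigcup O_v$ are connected to one another by chains of non-zero linking numbers. So they all lie on one side of the sphere, and the discs $\Delta_v$ lie there too. The other side contains only an arc of the unknot $Z$. That arc is unknotted, so $A$ is boundary parallel.

\emph{Both curves are parallel to the same $\ell_v$.} Complete $A$ to a torus by adding the annulus in $\partial M$ between these curves which misses $\partial P_v$. Let $Y$ be the side of this torus which does not contain $\Delta_v$. The union of $K_0$ and all the discs is connected, so it misses $Y$. Since $\ell_v$ bounds a disc outside $Y$, the complement of $Y$ is a solid torus with meridian $\ell_v$. The unknot $U_v$ winds once around this solid torus, which must therefore be unknotted. So $Y$ is a solid torus with longitude $\ell_v$, and $A$ is boundary parallel.

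In general, make $\partial A$ disjoint from $\partial P$ and induct on the number of curves of $A\cap P$. We may assume that they are essential in both surfaces, and so peripheral in $P$. An outermost one cuts off an annulus of $P$. Surgery along this annulus turns $A$ into two annuli of the same kind, each meeting $P$ in fewer curves. Both are boundary parallel. Hence $A$ is homotopic into $\partial M$ rel boundary, and so it is boundary parallel \cite{Wa}.
\end{proof}

\begin{prop}\label{p:unique}
Every orientation-preserving diffeomorphism $f$ of $(S^3,K)$ is isotopic, through diffeomorphisms of the pair, to one which preserves each $X_v$ and each $\Delta_v$, and hence each $R_v$.
\end{prop}

\begin{proof}
\emph{Step 1: the knot exteriors.} The manifold $X_v$ consists of two torus knot exteriors and a composing space whose fiber is $\ell_v$. The torus knot exteriors are pieces of the JSJ decomposition of the exterior of $K$ \cite{JS}. So is the composing space. For otherwise its fibration would extend across $\partial X_v$ and produce an essential annulus in $M$, contrary to Lemma \ref{l:annulus}.

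Isotope $f$ to preserve the JSJ decomposition. Let $Y$ be one of the two torus knot exteriors in $X_v$. The meridian of $Y$ links $K$ twice, so the same is true of $f(Y)$. If $f(Y)$ lay in $M$, then $K_0$ would be a satellite of a $(2,\pm q_v)$ torus knot with winding number 2. Its genus would then be at least $q_v-1$ \cite{Sch}. But $K_0$ is the closure of a word in $2N+24m$ band generators, so its genus is less than $q_v-1$.

The $q_u$ are distinct, so $f(Y)\subset X_v$. Thus $f$ preserves the two torus knot exteriors and their common neighbor, and $f(X_v)=X_v$.

\emph{Step 2: making the discs disjoint.} The surface $P'=f(P)$ has the same boundary slopes as $P$. Isotope it so that the boundaries are disjoint and the number of intersection curves is least. Any such curve is peripheral in both surfaces.

A curve which is outermost in $P'$ cuts off an annulus from each surface. The union of these annuli is boundary parallel by Lemma \ref{l:annulus}. The region of parallelism is a solid torus, so it contains no essential pair of pants. Pushing $P'$ across it reduces the number of curves. Therefore $P'\cap P=\emptyset$.

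\emph{Step 3: making the discs parallel.} Extend $f(P_v)$ to a disc $\Delta_v'$ bounded by $O_v$. It meets $L_0$ twice, and the linking numbers of $O_v$ show that it meets $U_v$ once and $U_0$ once. The sphere $\Delta_v\cup\Delta_v'$ therefore misses $U_u$ and $O_u$ for all $u\ne v$.

Since $G-v$ is connected, these components are connected to one another by non-zero linking numbers. So they all lie on one side of the sphere, along with the discs $\Delta_u$. Let $B$ be the ball on the other side.

Erase these components. What remains, $U_0\cup U_v$, is a trivial closed 2--braid with axis $O_v$. Both $\Delta_v$ and $\Delta_v'$ are fibers of its exterior, so the region between them in $B$ is a product. This region contains nothing which was erased. Hence $f(P_v)$ is parallel to $P_v$ in $M$. The product regions for different $v$ are disjoint, and we isotope across all of them.
\end{proof}

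\section{The reduction}
\label{s:reduction}

The next proposition replaces an isotopy by a walk through independent sets.

\begin{prop}\label{p:walk}
Let $\cK$ be a transverse representative of $K$ with $d(\cK)\le N-k+1$. Let $g$ and $g'$ be systems of gates on $\cK$, for possibly different markings. Then $I(g)\sim_kI(g')$.
\end{prop}

\begin{proof}
First suppose that $g$ and $g'$ are systems for the same marking $\phi$. The balls $\phi(R_v)$ are disjoint. So we may replace the gates of $g$ by those of $g'$ one at a time, and at each stage we have a system of gates for $\phi$. Replacing the gate at $v$ changes only $d_v$. By Proposition \ref{p:read}, we obtain a sequence of independent sets of size at least $k-1$ in which consecutive terms differ in at most one vertex.

By Lemma \ref{l:gate}, each marking $\phi$ therefore determines a single class under $\sim_k$. A system of gates for $\phi$ is also a system for every marking sufficiently close to $\phi$. Hence this class is constant along any isotopy of markings.

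By Proposition \ref{p:unique}, one of the two given markings is isotopic to a marking which has the same balls and discs as the other. Such markings have the same gates, and the proposition follows.
\end{proof}

In Appendix \ref{a:fronts} we associate a Legendrian front $\Lambda_I$ to each independent set $I$ with $|I|\ge k-1$. Its positive transverse push-off is $S^{|I|-k+1}\beta_I$. All of these fronts have the same classical invariants, and $\Lambda_{I-v}$ is Legendrian isotopic to $\Lambda_I$ whenever both are defined.

\begin{theorem}\label{t:equiv}
Let $G$ be 2--connected, let $I$ and $I'$ be independent sets of size $k\geq1$, and put $n=6N+1-k$. The following are equivalent.
\begin{enumerate}
\item $I\sim_kI'$.
\item The closed $n$--braids $\beta_I$ and $\beta_{I'}$ are joined by Markov moves through braids with at most $n+1$ strands.
\item $S\beta_I$ and $S\beta_{I'}$ are transversely isotopic.
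\item $\Lambda_I$ and $\Lambda_{I'}$ are Legendrian isotopic.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) implies (2) by Lemma \ref{l:destab}, and it implies (4) by Lemma \ref{l:front}. Taking push-offs shows that (4) implies (3).

Assume (2). By Theorem \ref{t:index}, each braid $\gamma$ in the sequence has $d(\gamma)\le N-k+1$. So the transverse knot $S^{N-k+1-d(\gamma)}\gamma$ is defined. Its isotopy class is unchanged by conjugations and by Markov moves of either sign within the sequence. At the two ends it is $S\beta_I$ and $S\beta_{I'}$. This proves (3).

Assume (3), and choose $v\in I$ and $v'\in I'$. By Lemma \ref{l:destab}, the closed braids $\beta_{I-v}$ and $\beta_{I'-v'}$ are transversely isotopic. Extend the isotopy to a contact isotopy of $S^3$. It carries the visible gates of the first braid to a system of gates on the second, with the same defects. Both braids have $d=N-k+1$. Propositions \ref{p:read} and \ref{p:walk} give $I-v\sim_kI'-v'$, and (1) follows.
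\end{proof}

\begin{theorem}\label{t:main}
Each of the following problems is PSPACE-hard under polynomial time many-one reductions.
\begin{enumerate}
\item Given two transverse knots, as closed braids, decide whether they are transversely isotopic.
\item Given two Legendrian knots, as fronts, decide whether they are Legendrian isotopic.
\item Given two closed $n$--braids, decide whether they are joined by Markov moves through braids with at most $n+1$ strands.
\end{enumerate}
This remains true when the two inputs are known to represent the same knot type and to have the same classical invariants.
\end{theorem}

\begin{proof}
Take an instance of the problem in Theorem \ref{t:isr}. We may assume that its threshold $k$ is at least 3, since the other cases are solvable in polynomial time. Proceed as follows.
\begin{center}
\fbox{\parbox{0.92\textwidth}{
(1) Add two vertices, each joined to all other vertices. Call the result $H$.\\
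(2) Subdivide each of the $m$ edges twice to obtain $G$.\\
(3) Lift the two given sets to sets $I,I'$ of size $k+m$ in $G$.\\
(4) Sort the word $\beta$ and write down $\beta_I$ and $\beta_{I'}$.\\
(5) Output $(S\beta_I,S\beta_{I'})$, or $(\Lambda_I,\Lambda_{I'})$, or $(\beta_I,\beta_{I'})$.
}}
\end{center}
The two new vertices lie in no independent set of size at least 2, so line (1) does not change the answer. It makes $H$, and hence $G$, 2--connected. Lines (2) and (3) do not change the answer, by Lemma \ref{l:graph}. Every line takes polynomial time. Now apply Theorem \ref{t:equiv} with threshold $k+m$.
\end{proof}

\begin{cor}
Unless {\rm NP} $=$ {\rm PSPACE}, there is no polynomial $p$ such that any two fronts of the same Legendrian knot, each with at most $c$ crossings and cusps, are related by $p(c)$ Legendrian Reidemeister moves.
\end{cor}

\begin{proof}
Such sequences would be certificates placing problem (2) in NP.
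\end{proof}

\begin{remark}
For links, the construction also gives a lower bound which needs no hypothesis from complexity theory. Omit the hub, the auxiliary strands and all letters which use them. Replace the exponent 4 by a different positive multiple of 4 on each edge of $G$, so that the linking numbers identify the components. The determinant in Lemma \ref{l:edge} still shows that adjacent components cannot both have one strand.

In any representative with at most $2N-k+1$ strands, the components with one strand therefore form an independent set of size at least $k-1$. A Markov move changes this set by at most one vertex. There are graphs in which the shortest sequences realizing $\sim_k$ have exponential length \cite{KMM}. By the proof of Lemma \ref{l:graph}, subdivision shortens them by at most a polynomial factor. We obtain pairs of closed $n$--braids which can be joined through braids with at most $n+1$ strands, but only by using more stabilizations than any polynomial in the lengths of their words.
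\end{remark}

\begin{remark}
We have not shown that the problems in Theorem \ref{t:main} belong to PSPACE. Our knots are satellites, and we do not know whether the results hold for hyperbolic knots. The knot type varies with the instance, so nothing here conflicts with the existence of fast algorithms for the unknot.
\end{remark}

\appendix

\section{Appendix: Changing closed braids to fronts}
\label{a:fronts}

Let $w$ be a word in the Artin generators of $B_n$. Draw its strands from left to right, numbered upwards. Draw $\sigma_i$ as an ordinary crossing of a front. To draw $\sigma_i^{-1}$, let the lower strand climb by a zigzag whose middle, leftward, segment crosses over the upper strand. Close the strands by $n$ nested arcs above the braid, each with two cusps. Call this front $\Lambda(w)$.

It satisfies $\tb\ge-n-2|w|$, and its positive transverse push-off is the closed braid $w$; see \cite{NT} for this correspondence between braids and fronts. Let $S_\pm$ be the Legendrian stabilizations. Then $S_-$ does not change the push-off, while $S_+$ changes it by $S$.

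When $\Lambda(w)$ is a knot, changes in $w$ have the following effects.
\begin{itemize}
\item[(F1)] A braid relation between positive letters is a Legendrian isotopy. So is moving a positive letter around the closure, from one end of $w$ to the other.
\item[(F2)] Inserting $\sigma_i\sigma_i^{-1}$ or $\sigma_i^{-1}\sigma_i$ is $S_-$. One Legendrian Reidemeister move removes the two crossings and leaves the zigzag.
\item[(F3)] Adding a top strand, together with a single letter $\sigma_n^{-1}$, is $S_+S_-^2$. The new loop is a connected summand, namely an unknot with $\tb=-4$ and rotation number $-1$. These numbers determine it \cite{EF}.
\end{itemize}

Let $w_I$ be the word for $\beta_I$ given by Section \ref{s:braids}, written in Artin generators. For $|I|\ge k-1$, define $\Lambda_I$ by applying $S_+$ to $\Lambda(w_I)$ exactly $|I|-k+1$ times, and then applying $S_-$ until $\tb=-\mu$. Here $\mu$ is a sufficiently large polynomial in $N$. The push-offs of the $\Lambda_I$ all have the same self-linking number, so the $\Lambda_I$ also share their rotation number.

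\begin{lemma}\label{l:front}
The polynomial $\mu$ can be chosen so that $\Lambda_{I-v}$ is Legendrian isotopic to $\Lambda_I$ whenever $v\in I$ and $|I|\ge k$.
\end{lemma}

\begin{proof}
We claim that two words of length at most $\ell$ for the same $n$--braid are related by (F1) and (F2), through words of length $O(\ell n^2)$. Let $\Theta$ be a positive word for the full twist. It is central, and for each $i$ it is equivalent by positive relations to a word beginning with $\sigma_i$. So we can replace each $\sigma_i^{-1}$ by a positive word followed by $\Theta^{-1}$. We can then move each $\Theta^{-1}$ to the right by inserting and cancelling copies of $\Theta\Theta^{-1}$.

In this way both words become a positive word followed by $\Theta^{-\ell}$. The two positive words represent the same braid, so they are related by positive relations \cite{Ga}. This proves the claim. Conjugation by a generator is also a combination of (F1) and (F2).

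By the proof of Lemma \ref{l:destab}, we pass from $w_I$ to $w_{I-v}$ by equalities of braids, conjugations by words of polynomial length, and one move (F3). So all intermediate fronts have $\tb$ bounded below by a polynomial in $N$.

Apply $S_+$ to each front before the move (F3) exactly $|I|-k+1$ times, and to each front after it $|I|-k$ times. Then apply $S_-$ to every front until $\tb=-\mu$. Stabilizations are well defined and commute, so consecutive fronts become Legendrian isotopic.
\end{proof}

\section{Appendix: \ Subdividing the graph}
\label{a:graphs}

Let $H$ have $m$ edges, and let $G$ be obtained by subdividing each edge twice. A \emph{lift} of an independent set $I$ of $H$ is an independent set of $G$ which consists of $I$ and one new vertex on each edge. Lifts exist, because at most one end of each edge lies in $I$. The first assertion below is classical; for results like the second see \cite{BBM}.

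\begin{lemma}\label{l:graph}
We have $\alpha(G)=\alpha(H)+m$. If $\tilde I,\tilde I'$ are lifts of independent sets $I,I'$ of size $k$, then $I\sim_kI'$ if and only if $\tilde I\sim_{k+m}\tilde I'$.
\end{lemma}

\begin{proof}
Order the vertices of $H$. For an independent set $A$ of $G$, let $\pi(A)$ consist of those vertices of $H$ in $A$ which have no earlier $H$--neighbor in $A$. This set is independent in $H$, and $\pi(\tilde I)=I$. Each discarded vertex of $H$ is the later end of an edge which carries no new vertex of $A$. Hence $|\pi(A)|\ge|A|-m$, and the first assertion follows.

Consider a step from $A$ to $A-w$ in a sequence realizing $\sim_{k+m}$. Then $|\pi(A)|\ge k$ and $\pi(A)-w\subset\pi(A-w)$. So $\pi(A)\sim_k\pi(A-w)$. This proves one implication.

For the other, note that any two lifts of a set of size at least $k$ are equivalent under $\sim_{k+m}$, by changing one edge at a time. Steps between sets of size at least $k$ therefore lift. It remains to lift a pair of steps from $A$ to $A-u$ to $A-u+v$, where $A$ is now an independent set of $H$ of size $k$.

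If $u$ and $v$ are not adjacent, pass through $A+v$ instead. Otherwise let $u,x,y,v$ be the subdivided edge. Choose a lift of $A$ in which $y$ is the only neighbor of $v$. Remove $y$, add $v$, remove $u$ and add $x$. The result is a lift of $A-u+v$.
\end{proof}

\begin{thebibliography}{MRST}\small

\bibitem[AK]{AK} P Alimonti, V Kann, \emph{Some APX-completeness results for cubic graphs}, Theoret. Comput. Sci. 237 (2000).

\bibitem[BBM]{BBM} V Bartier, N Bousquet, M M\"uhlenthaler, \emph{Independent set reconfiguration in $H$--free graphs}, Proceedings of WG 2024.

\bibitem[Be]{Be} D Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque 107--108 (1983).

\bibitem[BH]{BH} J\,S Birman, M\,D Hirsch, \emph{A new algorithm for recognizing the unknot}, Geom. Topol. 2 (1998) 175--220.

\bibitem[BKL]{BKL} J\,S Birman, K\,H Ko, S\,J Lee, \emph{A new approach to the word and conjugacy problems in the braid groups}, Adv. Math. 139 (1998).

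\bibitem[BM1]{BM1} J\,S Birman, W\,W Menasco, \emph{Studying links via closed braids IV: composite links and split links}, Invent. Math. 102 (1990); erratum, 160 (2005).

\bibitem[BM2]{BM2} J\,S Birman, W\,W Menasco, \emph{Stabilization in the braid groups I, II}, Geom. Topol. 10 (2006).

\bibitem[BCW]{BCW} J Breen, A Christian, A Wu, \emph{Hard Legendrian unknots}, arXiv:2604.27213.

\bibitem[DP1]{DP1} I Dynnikov, M Prasolov, \emph{Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions}, Trans. Moscow Math. Soc. (2013).

\bibitem[DP2]{DP2} I Dynnikov, M Prasolov, \emph{An algorithm for comparing Legendrian knots}, preprint (2023).

\bibitem[EF]{EF} Y Eliashberg, M Fraser, \emph{Topologically trivial Legendrian knots}, J. Symplectic Geom. 7 (2009).

\bibitem[Et]{Et} J\,B Etnyre, \emph{Legendrian and transversal knots}, in: Handbook of knot theory, Elsevier (2005).

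\bibitem[EH]{EH} J\,B Etnyre, K Honda, \emph{Cabling and contact structures}, Ann. of Math. 162 (2005).

\bibitem[EV]{EV} J\,B Etnyre, V V\'ertesi, \emph{Legendrian satellites}, Int. Math. Res. Not. (2018).

\bibitem[Ga]{Ga} F\,A Garside, \emph{The braid group and other groups}, Quart. J. Math. 20 (1969).

\bibitem[HLP]{HLP} J Hass, J\,C Lagarias, N Pippenger, \emph{The computational complexity of knot and link problems}, J. ACM 46 (1999).

\bibitem[Ho]{Ho} K Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

\bibitem[IDH]{IDH} T Ito, E\,D Demaine, N\,J\,A Harvey, C\,H Papadimitriou, M Sideri, R Uehara, Y Uno, \emph{On the complexity of reconfiguration problems}, Theoret. Comput. Sci. 412 (2011).

\bibitem[JS]{JS} W Jaco, P\,B Shalen, \emph{Seifert fibered spaces in 3--manifolds}, Mem. Amer. Math. Soc. 220 (1979).

\bibitem[KMM]{KMM} M Kami\'nski, P Medvedev, M Milani\v c, \emph{Shortest paths between shortest paths and independent sets}, Proceedings of IWOCA 2010.

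\bibitem[KT]{KT} D Koenig, A Tsvietkova, \emph{NP-hard problems naturally arising in knot theory}, Trans. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem[La1]{La1} M Lackenby, \emph{The efficient certification of knottedness and Thurston norm}, Adv. Math. 387 (2021).

\bibitem[La2]{La2} M Lackenby, \emph{A polynomial upper bound on Reidemeister moves for each link type}, arXiv:2602.09923.

\bibitem[LM]{LM} D\,J LaFountain, W\,W Menasco, \emph{Embedded annuli and Jones' conjecture}, Algebr. Geom. Topol. 14 (2014).

\bibitem[MRST]{MRST} A de Mesmay, Y Rieck, E Sedgwick, M Tancer, \emph{The unbearable hardness of unknotting}, Adv. Math. 381 (2021).

\bibitem[MSS]{MSS} A de Mesmay, M Schaefer, E Sedgwick, \emph{Link crossing number is NP-hard}, J. Knot Theory Ramifications 29 (2020).

\bibitem[MP]{MP} K Murasugi, J\,H Przytycki, \emph{An index of a graph with applications to knot theory}, Mem. Amer. Math. Soc. 508 (1993).

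\bibitem[NT]{NT} L Ng, D Thurston, \emph{Grid diagrams, braids, and contact geometry}, Proceedings of the G\"okova Geometry--Topology Conference 2008.

\bibitem[OS]{OS} S\,Yu Orevkov, V\,V Shevchishin, \emph{Markov theorem for transversal links}, J. Knot Theory Ramifications 12 (2003).

\bibitem[Sch]{Sch} H Schubert, \emph{Knoten und Vollringe}, Acta Math. 90 (1953).

\bibitem[Wa]{Wa} F Waldhausen, \emph{On irreducible 3--manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\bibitem[Wr]{Wr} N Wrinkle, \emph{The Markov theorem for transverse knots}, PhD thesis, Columbia University (2002).

\end{thebibliography}

\end{document}
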